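\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qlb}{\overline{\mathbb{Q}}_\ell}
\newcommand{\gal}[1]{\Gamma_{#1}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\mr}{\mathrm}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\gr}{gr}

\title{On motives of type $E_6$ over the rational numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F80, 14C15, 14D05.}
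\keywords{geometric Galois representation, motivic Galois group, cubic threefold}

\begin{document}
\begin{abstract}
We construct motives over $\Q$ whose Galois group is simply connected of type $E_6$. They have rank $27$, and they are cut out of \'etale triple covers of the Fano surfaces of an explicit rational family of cubic threefolds. In particular, for every prime $\ell$ there are representations $\mr{Gal}(\overline{\Q}/\Q) \to E_6(\Qlb)$ of geometric origin with Zariski-dense image. We also show that all the invariant tensors are algebraic, so that the motivic statement holds for Grothendieck motives without the standard conjectures.
\end{abstract}
\maketitle

\section{Introduction}
This note concerns the fields of definition of motives with exceptional Galois group. The subject begins with Serre's question (\cite[8.8]{serre:motivic}) whether $G_2$ or $E_8$ can be the Galois group of a motive. Dettweiler and Reiter (\cite{dr}) realized $G_2$, and Yun (\cite{yun}) realized $G_2$, $E_7$, and $E_8$, as $\ell$-adic monodromy groups of motives over $\Q$. Type $E_6$ is the only exceptional type whose Weyl group does not contain $-1$, and it behaves differently: the known examples (\cite{bcelmp}, \cite{klm}) are defined over CM fields or over unspecified number fields. We show that it too occurs over $\Q$. There are three results:
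\begin{itemize}
\item We attach to the cubic threefolds
\[
(x^2+xy+y^2)z-w^3+u \cdot q(x, y, z, w, u)=0,
\]
where $q$ is a variable quadratic form, a local system of rank $27$ on an open subset of $\mathbb{A}^{15}_{\Q}$. Its geometric and arithmetic monodromy groups are both $E_6$. (See Theorem \ref{mainthm}.)
\item By specialization we obtain, for every $\ell$, infinitely many representations $\mr{Gal}(\overline{\Q}/\Q) \to E_6(\Qlb)$ with Zariski-dense image, each occurring in $H^2(1)$ of a smooth projective surface over $\Q$. To our knowledge no such representation was previously known, even if one asks only that it be geometric in the sense of Fontaine--Mazur. (See Theorem \ref{galoisthm}.)
\item We prove that the underlying motives have Galois group $E_6$ in the strong sense of Definition \ref{galdef} below. Their coefficient field is $\Q(\sqrt{-3})$; with rational coefficients we obtain a $\Q$-form of $E_6$. (See Theorem \ref{motivethm} and Corollary \ref{rational}.)
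\end{itemize}
Earlier work, and what we take from it, is discussed at the start of \S \ref{construction}.

We first fix some terminology. We write $\gal{\Q}$ for $\mr{Gal}(\overline{\Q}/\Q)$, and $K=\Q(\zeta) \subset \CC$, where $\zeta$ is a primitive cube root of unity. The letter $\lambda$ denotes a finite place of $K$. By $E_6$ we mean the simply connected group; its center is $\mu_3$, and its two irreducible $27$-dimensional representations are faithful, dual to each other, and exchanged by the outer automorphism. The monodromy group of a local system or Galois representation is the Zariski closure of its image.

A `motive' is a pure motive over $\Q$ for homological equivalence, so that morphisms are classes of algebraic cycles defined over $\Q$. For a motive $M$, let $\langle M \rangle$ be the category of direct summands of finite sums of the $M^{\otimes r} \otimes (M^\vee)^{\otimes s}$. This category is not known in general to be Tannakian, which is why Serre's question is usually interpreted in terms of $\ell$-adic monodromy groups. We will be able to take it literally:
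\begin{defn}\label{galdef}
Let $M$ be a motive with coefficients in a number field, whose Betti realization $V$ lies in even degree, and let $G \subset \mr{GL}(V)$ be a reductive group. We say that $M$ `has Galois group $G$' if the Betti realization induces a tensor equivalence $\langle M \rangle \to \Rep(G)$.
\end{defn}

\section{Defining an $E_6$-local system over the rational numbers}\label{construction}
Patrikis (\cite{patrikis}) used deformation theory to construct geometric representations of $\gal{\Q}$ with monodromy of each exceptional type. In type $E_6$ the monodromy group is $E_6 \rtimes \Z/2$, and it becomes connected only over an imaginary quadratic field. Boxer, Calegari, Emerton, Levin, Madapusi Pera, and Patrikis (\cite{bcelmp}) then found motivic compatible systems with monodromy group $E_6$ over CM fields. These methods cannot reach $\Q$. They require regular Hodge--Tate weights, which are unavailable over $\Q$ (\cite[Remark 5.1]{bcelmp}); they also require complex conjugation to fix only a $36$-dimensional subspace of $\mf{e}_6$, whereas an inner involution fixes one of dimension $38$ or $46$.

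A geometric source of $E_6$ was discovered by Kr\"amer (\cite{kramer}), who showed that it is the convolution Tannaka group of the Fano surface of lines on a cubic threefold. Kr\"amer, Litt, and Maculan (\cite{klm}) proved that, in a versal family of complex cubic threefolds, the cohomology of the Fano surfaces twisted by a suitable character of finite order has connected monodromy group $E_6$. We take from them the idea of using this twisted cohomology. Their local systems live on level covers of the moduli space, so two problems remain: to find rational points on such a cover, and to control the scalars in the arithmetic monodromy group. We solve both by requiring the cubic to contain one particular singular cubic surface. The resulting family has at most $8$ moduli out of $10$, so it is not versal, and we compute its monodromy by a different argument.

We will use the following classical facts.
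\begin{thm}[Clemens--Griffiths \cite{cg}; see also \cite{ak} for (1), and {\cite[\S\S 2, 4]{gk}} for (3)]\label{classical}
Let $X \subset \PP^4$ be a complex cubic threefold, and let $F$ be its Fano scheme of lines.
\begin{enumerate}
\item In any family of cubic threefolds, the relative Fano scheme is smooth of relative dimension $2$ at every line that avoids the singular locus of its cubic. If $X$ is smooth, then $F$ is a connected surface with $\chi(\mc{O}_F)=6$.
\item If $X$ is smooth, the Abel--Jacobi map identifies $\Alb(F)$ with the intermediate Jacobian of $X$. One can identify $\Lie \Alb(F)$ with $\CC^5$ so that the derivative of the Albanese map takes each tangent space $T_l F$ isomorphically onto the two-dimensional subspace of $\CC^5$ that defines the line $l$.
\item Suppose $X$ is given by $g+uq_0=0$, where $g$ is a cubic form and $q_0$ a non-degenerate quadratic form in the first four coordinates, and suppose the complete intersection $C=\{g=q_0=0\} \subset \PP^3$ is a smooth curve. The lines through the node $o=(0:0:0:0:1)$ form a copy of $C$ in $F$. Sending $p+p'$ to the line residual to $\overline{op}+\overline{op'}$ defines the normalization $\nu \colon \Sym^2 C \to F$, which glues together two disjoint copies of $C$.
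\end{enumerate}
\end{thm}

Let $\PP^4_{\Q}$ have coordinates $x, y, z, w, u$, and write $\PP^3$ for the hyperplane $u=0$. Let $S \subset \PP^3$ be the surface defined by
\[
g=(x^2+xy+y^2)z-w^3= x_+ x_- z-w^3, \qquad x_{\pm}=x-\zeta^{\pm 1}y.
\]
Its singular points are the three vertices of the triangle $w=x_+x_-z=0$, and the three sides of this triangle are the only lines on $S$.\footnote{On a line in $S$ with $w \neq 0$, unique factorization would make $x_+$, $x_-$, and $z$ all proportional to $w$, which is impossible.} Let $S^\circ$ be the smooth locus. Over $K$, the map
\[
\PP^2 \to S, \qquad (a:b:c) \mapsto (x_+:x_-:z:w)=(a^3:b^3:c^3:abc)
\]
is the quotient by $\sigma(a:b:c)=(\zeta a: \zeta^{-1}b:c)$, and the fixed points of $\sigma$ lie over the singular points of $S$. Give $\PP^2$ the $\Q$-structure for which $\mr{Gal}(K/\Q)$ exchanges $a$ and $b$. Then the map is defined over $\Q$. So is $\sigma$, because $\mr{Gal}(K/\Q)$ also inverts $\zeta$. We therefore have a torsor under the \textit{constant} group $\Z/3$, with class
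\[
\eta \in H^1_{\text{\'et}}(S^\circ, \Z/3).
\]

For a quadratic form $q$ in all five variables, let $X_q$ be the cubic $g+uq=0$, so that $X_q \cap \PP^3=S$. It is smooth along $S^\circ$. It is smooth at a singular point of $S$ exactly when $q$ does not vanish there, and its tangent hyperplane at that point is then $\PP^3$. Let $A \subset \mathbb{A}^{15}_{\Q}$ be the open set of $q$ that vanish at none of the three singular points, and let $B \subset A$ be the open set where $X_q$ is smooth; it is non-empty by Bertini's theorem. Let $\pi \colon \mc{F} \to A$ be the relative Fano scheme, with fibers $F_q$.

For $q \in A$, a line of $X_q$ through a singular point of $S$ lies in the tangent hyperplane, hence in $S$. So $l \mapsto p(l)= l \cap \PP^3$ is a morphism to $S^\circ$, defined on all of $\mc{F}$ except the locus of the three lines of $S$. By Theorem \ref{classical}(1), $\mc{F}$ is regular along that locus, which has codimension two. By purity, $p^*\eta$ extends uniquely to a $\Z/3$-torsor
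\[
\mc{Y} \to \mc{F}.
\]
We write $Y_q$ for its fibers over $A$, and again $\sigma$ for the deck transformation. Let $L$ be the rank one local system attached to this torsor and the character $\sigma \mapsto \zeta$; we use the same letter for the local system on $S^\circ$ attached to $\eta$. Thus $H^i(F_q, L)$ and $H^i(F_q, L^{-1})$ are the two non-trivial eigenspaces of $\sigma$ on $H^i(Y_q, K)$. Over $B$, put
\[
V= R^2 \pi_* L(1).
\]
This denotes a $K$-local system on $B(\CC)$. The same formula defines lisse $K_\lambda$-sheaves $V_\lambda$ on the $\Q$-variety $B$.

\begin{thm}\label{mainthm}
For $q \in B(\CC)$ we have $H^i(F_q, L)=0$ for $i \neq 2$, and $V_q$ has dimension $27$ and Hodge numbers $(6, 15, 6)$. There is a trilinear form $\tau$ on $V$, induced by a family of algebraic cycles defined over $\Q$, whose stabilizer $G_q \subset \mr{GL}(V_q)$ is a connected, simply connected group of type $E_6$. The image of $\pi_1(B(\CC), q)$ is a Zariski-dense subgroup of $G_q(K)$, and for every $\lambda$ the image of the arithmetic fundamental group $\pi_1^{\text{\rm\'et}}(B, q)$ is a Zariski-dense subgroup of $G_q(K_\lambda)$.
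\end{thm}

\begin{eg}\label{model}
The proof is guided by a classical model of the representation. Let $W$ have dimension $6$. Then $E_6$ is the stabilizer of the cubic form
\[
(w_1, \omega, w_2) \mapsto \mr{Pf}(\omega)+\omega(w_1, w_2)
\]
on $W \oplus \wedge^2 W^\vee \oplus W$. The form has $45$ monomials, which, as Cartan knew, match the $45$ triangles on a smooth cubic surface. Our $\tau$ will be integration over the variety of triangles on $X_q$. The three summands will appear when $X_q$ acquires a node, with $W$ the twisted cohomology of the curve of lines through the node.
\end{eg}

\section{Proof of Theorem \ref{mainthm}}
We first construct $\tau$, and then bound the monodromy from below. Both steps use the fact that $\eta$ sums to zero over collinear points.

\begin{lemma}\label{collinear}
Let $R$ be a $\Q$-scheme, let $m \subset \PP^3_R$ be a family of lines, and suppose that $m \cap S= p_1+p_2+p_3$ as relative divisors on $m$, with $p_i \in S^\circ(R)$. Then $\sum_i p_i^* \eta=0$ in $H^1_{\text{\rm\'et}}(R, \Z/3)$.
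\end{lemma}
\proof
Let $U$ be the variety of lines in $\PP^3$ that avoid the singular points of $S$. None of these lines lies in $S$, so the incidence scheme $Z=\{(m, p): p \in m \cap S\}$ is finite flat of degree $3$ over $U$, and it maps to $S^\circ$. Let $\eta_U \in H^1_{\text{\'et}}(U, \Z/3)$ be the trace of $\eta|_Z$ (\cite[XVII.6.2.3]{sga4}). The trace commutes with base change, and on stalks it is the sum with multiplicities. So $\sum p_i^* \eta$ is the pullback of $\eta_U$, and it suffices to show $\eta_U=0$.

The complement of $U$ in the Grassmannian has codimension two, so $U$ is geometrically simply connected. Hence $\eta_U$ vanishes if it vanishes at one rational point. The line $y=z=0$ meets $S$ in $3p$, where $p=(1:0:0:0) \in S^\circ(\Q)$. The value of $\eta_U$ there is $3p^* \eta=0$.
\endproof

Let $\Phi$ be the variety of tuples $(\Pi, l_1, l_2, l_3)$, with $\Pi \subset \PP^4$ a plane and $l_i \subset \Pi$ lines. It is smooth and projective of dimension $12$. It carries a vector bundle of rank $9$, whose fiber is the space of cubic forms on $\Pi$ modulo the equation of $l_1+l_2+l_3$. This bundle is generated by the cubic forms on $\PP^4$. For a smooth cubic $X$ with Fano surface $F$, let $T(X) \subset \Phi$ be the zero scheme of the corresponding section. A smooth cubic threefold contains no plane, so $T(X)$ parametrizes the ordered triangles $X \cap \Pi=l_1+l_2+l_3$. Forgetting $\Pi$ gives a morphism $j \colon T(X) \to F^3$. Let $f \colon \mc{T} \to B$ be the family of the $T(X_q)$.

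\begin{lemma}\label{triangles}
The scheme $T(X)$ is a local complete intersection of pure dimension $3$, it varies flatly with $X$, and $j$ is injective on geometric points. The sum of the three $\Z/3$-torsors on $\mc{T}$ obtained by pulling back $\mc{Y} \to \mc{F}$ is trivial.
\end{lemma}
\proof
Fix a line $l \subset X$. The conics residual to $l$ are the fibers of the projection $\mr{Bl}_l X \to \PP^2$, so the general one is smooth. Hence the triangles having $l$ as a side form a set of dimension at most one, and $\dim T(X) \leq 3$. This is the expected dimension $12-9$, which gives the first two assertions.

The lines $l_i$ determine $\Pi$ unless they are all equal. If two distinct planes met $X$ in $3l$, their span would be tangent to $X$ all along $l$. This is impossible, since the Gauss map of a smooth cubic is finite. So $j$ is injective.

Let $\mc{T}^\circ \subset \mc{T}$ be the open set where no $l_i$ lies in $S$. There the line $m=\Pi \cap \PP^3$ meets $S$ in $p(l_1)+p(l_2)+p(l_3)$, so the sum torsor has a section over $\mc{T}^\circ$ by Lemma \ref{collinear}. As $S$ contains only three lines, the first paragraph shows that $\mc{T} - \mc{T}^\circ$ has codimension at least two. The total space of the torsor is Cohen--Macaulay, being \'etale over $\mc{T}$. So the idempotent function that cuts out the section extends, and the section extends with it.
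\endproof

Fix a trivialization, over $\Q$, of the sum torsor. It trivializes $j^* L^{\boxtimes 3}$, and we define
\[
\tau \colon V_\lambda^{\otimes 3} \to R^6 f_* (j^* L^{\boxtimes 3})(3)= R^6 f_* K_\lambda(3) \xrightarrow{\mr{Tr}} K_\lambda.
\]
This is a morphism of sheaves on the $\Q$-variety $B$, and it is the $\lambda$-adic completion of the analogous map $V^{\otimes 3} \to K$. Thus the topological and the arithmetic fundamental groups both act through $G_q$. The trivialization also singles out an open and closed subscheme $\widetilde{T}_q$ of $T(X_q) \times_{F_q^3} Y_q^3$, of degree $9$ over $T(X_q)$, and $9\tau$ is integration over $\widetilde{T}_q$. So $\tau$ is induced by an algebraic cycle.

For the rest of this section we work over $\CC$, with complex coefficients.

\begin{lemma}\label{nonzero}
For $q \in B(\CC)$, integration over $T(X_q)$ is a non-zero linear form on $H^6(F_q^3, L^{\boxtimes 3})$. The same holds with $L^{-1}$ in place of $L$.
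\end{lemma}
\proof
Write $T=T(X_q)$. By Poincar\'e duality the two linear forms are cohomology classes on $F_q^3$, with coefficients in mutually dual local systems, and they come from classes supported on $j(T)$. Since $j$ is a homeomorphism onto its image, our trivialization extends to a neighborhood of $j(T)$. There both classes become the ordinary cycle class $j_*[T]$. Their cup product is therefore the ordinary self-intersection number $(j_*[T])^2$, and it is enough to show that this is non-zero.

By flatness this number is the same for all smooth cubics, so we may compute it for a general cubic $X$. Then $T=T(X)$ is smooth by Bertini's theorem. It avoids the locus $l_1=l_2=l_3$, which has dimension $8<9$ in $\Phi$. Away from that locus $\Pi$ is the span of the $l_i$, so $j$ is a closed immersion.

Let $\mc{P} \subset \CC^5 \otimes \mc{O}_T$ be the tautological bundle of rank $3$ defined by $\Pi$. Plane sections of $X$ are rationally equivalent, so by Theorem \ref{classical}(2) the sum map $F^3 \to \Alb(F)$ is constant on $T$, and along $T$ its derivative has image $\mc{P}$. The derivative thus induces a surjection from the normal bundle of $T$ onto $\mc{P}$, which is an isomorphism as both have rank $3$. Hence $(j_*[T])^2= -\int_T c_3(\mc{P}^\vee)$. A general linear form on $\CC^5$ gives a section of $\mc{P}^\vee$ with reduced zero scheme, namely the set of ordered triangles on a smooth cubic surface. So $(j_*[T])^2=-6 \cdot 45=-270$.
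\endproof

We turn to the lower bound. Let $D'$ be the space of quadratic forms $q_0(x, y, z, w)$ for which $C= S \cap \{q_0=0\}$ is a smooth curve, and let $D \subset D'$ be the dense open subset where $q_0$ is non-degenerate. Such a curve has genus $4$ and lies in $S^\circ$. Its triple cover $\widetilde{C}$ is a smooth plane sextic, hence connected, so $L|_C$ is non-trivial. Thus $H^i(C, L)=0$ for $i \neq 1$, and the spaces
\[
W=H^1(C, L)
\]
form a local system of rank $6$ on $D'$. We bound its monodromy using the derivative of the period map, a method used for twisted cohomology in \cite{lls} and \cite{klm}; here one explicit curve is enough.

\begin{lemma}\label{curves}
The Lie algebra of the monodromy group of $W$, on $D'$ or equivalently on $D$, contains $\mf{sl}(W)$.
\end{lemma}
\proof
Let $\mf{h}$ be the complexified Lie algebra of the monodromy group of $H^1(\widetilde{C}, \Q)$. For a tangent vector $v$ to $D'$, regard the derivative of the period map $\theta(v) \colon H^{1,0} \to H^{0,1}$ as an endomorphism of $H^1(\widetilde{C}, \CC)$ that kills $H^{0,1}$. On a finite cover of $D'$ the $\mf{h}$-invariant tensors form constant variations of Hodge structure (\cite[4.1.2]{deligne:hodge}), so $\theta(v)$ annihilates them. The connected monodromy group is semisimple (\cite[4.2.9]{deligne:hodge}), so it is the stabilizer of its invariant tensors. Hence $\theta(v) \in \mf{h}$. The complex conjugate of $\theta(v)$ also lies in $\mf{h}$, and it is the adjoint of $\theta(v)$ for the Hodge metric.

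Now take $q_0=x_+^2+x_-^2+z^2 \in D'$, so that $\widetilde{C}$ is the Fermat sextic. By Griffiths' description (\cite[\S 6.1]{voisin}), $H^{1,0}$ and $H^{0,1}$ are the parts of degree $3$ and $9$ of $\CC[a, b, c]/(a^5, b^5, c^5)$. Up to a non-zero constant, $\theta(v)$ is multiplication by the sextic $v(a^3, b^3, c^3, abc)$. Since $\sigma$ has determinant one, these identifications respect its action. After exchanging $a$ and $b$ if necessary, $W$ has the basis
\[
e_1=a^2b, \quad e_2=b^2c, \quad e_3=c^2a, \quad f_1=a^3b^2c^4, \quad f_2=a^4b^3c^2, \quad f_3=a^2b^4c^3.
\]
These are eigenvectors, with distinct characters, for the diagonal automorphisms of the Fermat curve, so they are orthogonal for the Hodge metric. Each of the following sextics is a quadratic monomial in $a^3, b^3, c^3, abc$. It acts as indicated and kills the other five basis vectors:
\[
\begin{array}{c|c|c|c|c|c}
abc^4 & a^3c^3 & a^4bc & a^3b^3 & ab^4c & b^3c^3 \\ \hline
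e_1 \mapsto f_1 & e_2 \mapsto f_1 & e_2 \mapsto f_2 & e_3 \mapsto f_2 & e_3 \mapsto f_3 & e_1 \mapsto f_3
\end{array}
\]
So the image of $\mf{h}$ in $\mf{gl}(W)$ contains the elementary matrices, in both directions, along the edges of a connected graph on the basis. These generate $\mf{sl}(W)$.
\endproof

Let $\Delta=A-B$. For $q \in A$, any singular point of $X_q$ lies in the chart $u=1$, where $q$ ranges over all polynomials of degree at most two. Being singular at a given point of this chart imposes five independent affine-linear conditions on $q$. The variety of pairs consisting of $q$ and such a point is therefore an affine bundle over $\mathbb{A}^4$, and $\Delta$ is irreducible.

Let $q_0 \in D$. At a singular point of $X_{q_0}$ in the chart $u=1$, we have $q_0+g=0$ and, by Euler's identity, $2q_0+3g=0$. So $q_0=g=0$ and $dq_0=-dg$ there, and since $C$ is smooth the point must be the origin $o$. It is a non-degenerate critical point of $q_0+g$. Near $q_0$, then, $\Delta$ is the zero locus of the critical value of $q+g$ at its unique critical point near $o$. For
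\[
q=q_0+tu^2
\]
this critical value is $t$. Hence a small loop $\gamma$ around $t=0$ is a meridian of $\Delta$ at a smooth point. We take our base point $q \in B(\CC)$ on $\gamma$, and we let $\mf{m} \subset \mf{gl}(V_q)$ be the Lie algebra of the monodromy group of $V$. It is semisimple, by \cite[4.2.9]{deligne:hodge} applied to $\mc{Y} \to B$.

\begin{lemma}\label{degeneration}
We have $H^i(F_q, L)=0$ for $i \neq 2$, and $\gamma$ acts unipotently on $V_q$. There is a subalgebra $\mf{s} \cong \mf{sl}(W)$ of $\mf{m}$ that commutes with $\gamma$, and as $\mf{s}$-modules
\[
V_q \cong W \oplus \wedge^2 W^\vee \oplus W.
\]
\end{lemma}
\proof
Restrict $\mc{F}$ to the forms $q_0+tu^2$, with $(q_0, t) \in D \times \mathbb{A}^1$. Along $t=0$ this family is smooth away from the curves $C \subset F_{q_0}$ of lines through $o$. We first find its local structure along $C$. In the chart $u=1$, write a line as $\{v+sp : s \in \CC\}$, with $p \in \PP^3$ and $v \in \CC^4/\CC p$ (choosing representatives locally). Expanding $t+q_0+g$ in powers of $s$, the line lies on the cubic if and only if
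\[
g(p)=0, \qquad q_0(p)+O(|v|)=0, \qquad 2q_0(p, v)+O(|v|^2)=0, \qquad t=-q_0(v)+O(|v|^3),
\]
where $q_0(\cdot, \cdot)$ is the bilinear form of $q_0$. At $v=0$ and $p \in C$, the first three equations have independent differentials. They define a smooth threefold, in which $C$ has normal space $p^\perp/\CC p$. The form $q_0$ is non-degenerate on this plane. By the Morse lemma with parameters, the family is locally the product of $\xi_1 \xi_2=t$ with a smooth family over $D$. The two branches at $p$ correspond to the two rulings of the quadric $q_0=0$. Let $\epsilon$ be the sign character by which $\pi_1(D)$ permutes the rulings.

Let $\Psi$ be the complex of nearby cycles of $L$ along $t=0$. By the local form, its only cohomology sheaves are $\mc{H}^0=L$ and $\mc{H}^1= L|_C \otimes \epsilon$, and $\gamma$ acts trivially on both. So $\gamma$ acts unipotently on $V_q$. On the special fibers we also have the exact sequence
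\[
0 \to L \to \nu_* \nu^* L \to L|_C \otimes \epsilon \to 0.
\]
Thus, in the family over $D$, the complex $\Psi$ is a successive extension of
\begin{equation}\label{pieces}
(L|_C \otimes \epsilon)[-1], \qquad \nu_* \nu^* L, \qquad (L|_C \otimes \epsilon)[-1].
\end{equation}

Next we identify $\nu^*L$. For general $p, p' \in C$, the chord $\overline{pp'}$ avoids the singular points of $S$. The plane spanned by $o$, $p$, and $p'$ cuts $X_{q_0}$ in $\overline{op}+\overline{op'}+\nu(p+p')$, so the third point of $S$ on the chord is the point where $\nu(p+p')$ meets $\PP^3$. By Lemma \ref{collinear}, the pullback of $\nu^*L$ to $C \times C$ is $L^{-1} \boxtimes L^{-1}$. This holds on a dense open subset of the smooth total space over $D$, and hence everywhere on it. The isomorphism respects the exchange of factors, since on both sides the exchange acts trivially on the stalks along the diagonal. Taking invariants in the K\"unneth formula, we find that $H^*(\Sym^2 C, \nu^*L)$ lies in degree $2$, where it is $\wedge^2 H^1(C, L^{-1})= \wedge^2 W^\vee$.

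All three complexes in (\ref{pieces}) therefore have fiberwise cohomology only in degree $2$. By proper base change $H^i(F_q, L)=0$ for $i \neq 2$. Moreover, consider the action of $\pi_1(D) \times \gamma^{\Z}$ on $V_q$, obtained by pushing loops in $D$ to a small non-zero value of $t$. It preserves a filtration with graded pieces $W \otimes \epsilon$, $\wedge^2 W^\vee$, and $W \otimes \epsilon$. Let $\mf{m}_0 \subset \mf{m}$ be the Lie algebra of the Zariski closure of this action; it commutes with $\gamma$. The map $\mf{m}_0 \to \mf{gl}(\gr V_q)$ has nilpotent kernel, and by Lemma \ref{curves} its image contains $\mf{sl}(W)$, acting in the natural way. We take $\mf{s}$ to be a Levi subalgebra of the preimage of $\mf{sl}(W)$.
\endproof

\begin{lemma}\label{irreducible}
The $\mf{m}$-module $V_q$ is irreducible.
\end{lemma}
\proof
Decompose $V_q$ into irreducible $\mf{m}$-modules, and let $V'$ be the summand containing $\wedge^2 W^\vee$. Its dimension is at least $15>27/2$, so it is the only irreducible submodule of its dimension. It is therefore stable under $\pi_1(B(\CC))$, which normalizes $\mf{m}$.

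Suppose $V' \neq V_q$. Then $V'$ is multiplicity-free as an $\mf{s}$-module. Since $\gamma$ is unipotent and commutes with $\mf{s}$, it acts trivially on $V'$. As $\Delta$ is irreducible, the conjugates of $\gamma$ generate the kernel of $\pi_1(B(\CC)) \to \pi_1(A(\CC))$. But $A(\CC)$ is the complement of three independent hyperplanes in $\CC^{15}$, so $\pi_1(A(\CC))=\Z^3$. The monodromy of $V'$ is thus abelian, which is absurd because $\mf{s}$ acts non-trivially on $V'$.
\endproof

Since $B$ is connected, Lemma \ref{degeneration} gives the vanishing and the dimension asserted in the theorem at every point of $B(\CC)$. The K\"unneth formula then identifies $H^6(F_q^3, L^{\boxtimes 3})$ with $V_q^{\otimes 3}$, so $\tau \neq 0$ by Lemma \ref{nonzero}. The last lemma is pure group theory.

\begin{lemma}\label{lie}
Let $\mf{g} \subset \mf{gl}(V_q)$ be a Lie subalgebra that contains $\mf{m}$ and annihilates $\tau$. Then $\mf{g} \cong \mf{e}_6$.
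\end{lemma}
\proof
The algebra $\mf{g}$ acts irreducibly, and it contains no non-zero scalar because $\tau \neq 0$. So it is semisimple. If it were not simple, $V_q$ would have a tensor factor of dimension $3$. The algebra $\mf{s}$ would act trivially on that factor, so all multiplicities in the $\mf{s}$-module $V_q$ would be divisible by $3$. They are $2$ and $1$, so $\mf{g}$ is simple.

Its rank $n$ is at least $5$, and $V_q$ is not self-dual even as an $\mf{s}$-module. So $\mf{g}$ has type $A_n$, $D_n$ with $n$ odd, or $E_6$. In type $D_n$, an irreducible representation that is not self-dual has dimension at least $2^{n-1}$. This leaves only $D_5$, whose irreducible representations of dimension less than $45$ have dimensions $1$, $10$, and $16$. In type $A_n$ with $n \geq 5$, the non-trivial irreducible representations of dimension at most $27$ are, up to duality, the standard ones, $\wedge^2$ for $n=5, 6$, and $\Sym^2$ and $\wedge^3$ for $n=5$. The last four have dimensions $15$, $21$, $21$, and $20$. This leaves only $\mf{sl}_{27}$, which annihilates no non-zero trilinear form.
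\endproof

We can now finish the proof of the theorem. Lemma \ref{lie} applies to both $\mf{m}$ and $\Lie G_q$, so they are equal. The identity component $G_q^0$ is thus of type $E_6$, and it is simply connected because it has an irreducible representation of dimension $27$. Conjugation by an element of $G_q$ preserves the isomorphism class of this representation, so it is an inner automorphism of $G_q^0$. By Schur's lemma $G_q \subset \mathbb{G}_m \cdot G_q^0$. The scalars fixing $\tau$ form $\mu_3$, which is the center of $G_q^0$. Hence $G_q=G_q^0$, and the image of $\pi_1(B(\CC))$ is Zariski-dense in it. The image of the arithmetic fundamental group contains this image and fixes $\tau$, so it too is Zariski-dense in $G_q$.

It remains to compute the Hodge numbers. The space $H^i(F_q, L \otimes \mc{O})$ is a Hodge summand of $H^i(F_q, L)$, so it vanishes for $i \neq 2$. The line bundle $L \otimes \mc{O}$ is torsion, so $h^{0,2}=\chi(\mc{O}_{F_q})=6$. The same argument for $L^{-1}$ gives $h^{2,0}=6$, and then $h^{1,1}=15$. \qed

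\begin{rmk}
The two arithmetic features of $S$ have separate roles. Had we used the split surface $xyz=w^3$, the deck group would have been $\mu_3$, and complex conjugation would have exchanged $V_\lambda$ with its dual. The norm form $x^2+xy+y^2$ prevents this. The rational line meeting $S$ in a triple point, used in Lemma \ref{collinear}, ensures that $\gal{\Q}$ fixes $\tau$ and does not merely scale it by a cubic character.
\end{rmk}

\section{Construction of geometric Galois representations}
Let $q \in B(\Q)$. Then $Y_q$ is a smooth projective surface over $\Q$, with an automorphism $\sigma$ defined over $\Q$. The fiber of $V_\lambda$ at $q$ is an eigenspace of $\sigma$ on $H^2_{\text{\'et}}(Y_{q, \overline{\Q}}, K_\lambda)(1)$, and by Theorem \ref{mainthm} it defines a homomorphism
\[
\rho_{q, \lambda} \colon \gal{\Q} \to G_q(K_\lambda).
\]

\begin{thm}\label{galoisthm}
Let $\Sigma$ be a finite set of finite places of $K$.
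\begin{enumerate}
\item For every $q \in B(\Q)$, the $27$-dimensional representations $\rho_{q, \lambda}$ form a compatible system. They are unramified almost everywhere and de Rham, with Hodge--Tate weights $-1$, $0$, $1$ of multiplicities $6$, $15$, $6$.
\item For all $q \in B(\Q)$ outside a thin set, and in particular for a Zariski-dense set of $q$, the image of $\rho_{q, \lambda}$ is Zariski-dense in $G_q$ for every $\lambda \in \Sigma$.
\item There is a sequence $q_1, q_2, \ldots$ in $B(\Q)$ such that $\rho_{q_1, \lambda} \times \cdots \times \rho_{q_r, \lambda}$ has Zariski-dense image in $G_{q_1} \times \cdots \times G_{q_r}$ for all $r \geq 1$ and all $\lambda \in \Sigma$.
\end{enumerate}
\end{thm}
\proof
The eigenspace of $\sigma$ in question occurs only in degree $2$. So, at a prime of good reduction for $(Y_q, \sigma)$, the Lefschetz formula expresses the traces of the powers of Frobenius on it through point counts on twists of the reduction, and these are independent of $\lambda$. The rest of (1) follows from smooth proper base change, the de Rham comparison theorem, and the Hodge numbers in Theorem \ref{mainthm}.

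For (2) we use Serre's form of Hilbert irreducibility (\cite[\S 10.6]{serre:mw}): given a continuous homomorphism from $\pi_1^{\text{\'et}}(B)$ to an $\ell$-adic Lie group, the points of $B(\Q)$ at which its specialization has a smaller image form a thin set. Apply this to $V_\lambda$ for each $\lambda \in \Sigma$. A finite union of thin sets is thin, and its complement is Zariski-dense because $B$ is open in affine space.

For (3), suppose $q_1, \ldots, q_r$ have been chosen. Consider the sum of $V_\lambda$ and the pullbacks to $B$ of $\rho_{q_1, \lambda}, \ldots, \rho_{q_r, \lambda}$. Its monodromy group surjects onto $G_{q_1} \times \cdots \times G_{q_r}$. It also contains the geometric monodromy group, which is the remaining factor $E_6$. So it is the full product, and Serre's theorem provides $q_{r+1}$.
\endproof

For any prime $\ell$, taking $\Sigma$ to contain a place above $\ell$ gives infinitely many representations $\gal{\Q} \to E_6(\Qlb)$ with Zariski-dense image. By (3), they can be chosen so that no two become isomorphic over any number field. Composing with the adjoint representation, a summand of $V_\lambda \otimes V_\lambda^\vee$, realizes the adjoint group of type $E_6$ as well.

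\section{A sharper result for Grothendieck motives}
For $q \in B(\Q)$, let $e \in K[\sigma]$ be the idempotent with $eH^*(Y_q, K)=H^*(F_q, L)$, and put
\[
M_q=(Y_q, e, 1).
\]
This is a motive over $\Q$ with coefficients in $K$. By Theorem \ref{mainthm} its Betti realization is $V_q$, so no K\"unneth projector is needed. Its dual is $(Y_q, \bar{e}, 1)$. Write $V_q^{r,s}=V_q^{\otimes r} \otimes (V_q^\vee)^{\otimes s}$, and call an element of this space algebraic if it is a $K$-linear combination of classes of cycles on $Y_q^{r+s}$ defined over $\Q$. Algebraic tensors are preserved by tensor product, permutation of factors, and contraction, and the identity in $V_q^{1,1}$ is algebraic.

We need one result from invariant theory. For a finite-dimensional Hermitian space $H$, let $\mathsf{T}=\bigoplus_{r, s} H^{\otimes r} \otimes (H^\vee)^{\otimes s}$, and let $*$ be the conjugate-linear involution of $\mathsf{T}$ induced by the Hermitian form. Schrijver (\cite{schrijver}) proves that a graded subalgebra of $\mathsf{T}$ that is closed under contraction and $*$, and is non-degenerate, equals $\mathsf{T}^{G'}$ for some subgroup $G'$ of the unitary group.\footnote{Non-degenerate means not contained in the mixed tensor algebra of a proper subspace of $H$. This holds whenever the subalgebra contains the identity of $H$.}

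\begin{thm}\label{motivethm}
For every $q \in B(\Q)$, all $G_q$-invariant tensors in the spaces $V_q^{r,s}$ are algebraic. If $\rho_{q, \lambda}$ has Zariski-dense image for some $\lambda$, as it does for all $q$ outside a thin set, then $M_q$ has Galois group $G_q$, a simply connected group of type $E_6$.
\end{thm}
\proof
Give $H=V_q \otimes_K \CC$ a Hermitian form invariant under a maximal compact subgroup of $G_q(\CC)$. The tensor $\tau \in V_q^{0,3}$ is algebraic. Integration over the same cycle $\widetilde{T}_q$, with $L^{-1}$ in place of $L$, gives an algebraic tensor $\tau' \in V_q^{3,0}$. It is non-zero by Lemma \ref{nonzero}, and it is fixed by the monodromy of $V$, hence by $G_q$. The tensor $\tau^*$ is also $G_q$-invariant. The invariants of $E_6$ in $H^{\otimes 3}$ form a line, so $\tau^*$ is a multiple of $\tau'$.

Let $\mc{A} \subset \mathsf{T}$ be the smallest subalgebra that contains $\tau$, $\tau^*$, and the identity of $H$, and is closed under permutation of factors and contraction. It is spanned over $\CC$ by algebraic tensors, and it satisfies Schrijver's hypotheses. So $\mc{A}=\mathsf{T}^{G'}$ for some group $G'$. This group fixes $\tau$, so it lies in $G_q(\CC)$, and $\mc{A}$ contains every $G_q$-invariant tensor. The algebraic tensors form a $K$-subspace of $V_q^{r,s}$, so the first assertion follows.

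Conversely, algebraic tensors are fixed by $\gal{\Q}$. If $\rho_{q, \lambda}$ has Zariski-dense image, they are therefore $G_q$-invariant. The Betti realization is then a fully faithful tensor functor $\langle M_q \rangle \to \Rep(G_q)$. Since $G_q$ is reductive and $V_q$ is faithful, every representation of $G_q$ is a summand of a finite sum of the $V_q^{r,s}$. So the functor is an equivalence.
\endproof

For such $q$ and $\lambda$, the theorem includes the Tate conjecture for all the motives $M_q^{\otimes r} \otimes (M_q^\vee)^{\otimes s}$: as $G_q$ is connected, a $\lambda$-adic class fixed by an open subgroup of $\gal{\Q}$ is $G_q$-invariant. Finally, we pass to rational coefficients, the setting of Serre's question.

\begin{cor}\label{rational}
There are motives over $\Q$, of rank $54$ and with coefficients in $\Q$, whose Galois group is a connected, simply connected group of type $E_6$ over $\Q$.
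\end{cor}
\proof
Choose $q$ such that $M_q$ has Galois group $G_q$, and let $M'=(Y_q, e+\bar{e}, 1)$. The idempotent $e+\bar{e}$ has rational coefficients, and $M' \otimes K=M_q \oplus M_q^\vee$. Let $G''$ be the $\Q$-group fixing all algebraic tensors on the Betti realization of $M'$. By Theorem \ref{motivethm}, these tensors span over $K$ exactly the $G_q$-invariant tensors on $V_q \oplus V_q^\vee$. A reductive group is the stabilizer of its invariant tensors, so $G''_K=G_q$, and every $G''$-invariant tensor is algebraic. As before, it follows that $M'$ has Galois group $G''$.
\endproof

We expect that when $M_q$ has Galois group $E_6$, the image of $\rho_{q, \lambda}$ is Zariski-dense for \textit{every} $\lambda$. We have not proved this: Theorem \ref{galoisthm} treats any finite set of places prescribed in advance, but the excluded thin set depends on that choice. Nor does our use of Hilbert irreducibility exhibit a particular quadratic form $q$ that works.

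\begin{thebibliography}{BCE+19}

\bibitem[AK77]{ak}
A.~Altman and S.~Kleiman, \emph{Foundations of the theory of Fano schemes}, Compositio Math. \textbf{34} (1977), 3--47.

\bibitem[BCE+19]{bcelmp}
G.~Boxer, F.~Calegari, M.~Emerton, B.~Levin, K.~Madapusi Pera, and S.~Patrikis, \emph{Compatible systems of Galois representations associated to the exceptional group $E_6$}, Forum Math. Sigma \textbf{7} (2019), e4; arXiv:1805.09777.

\bibitem[CG72]{cg}
C.~H.~Clemens and P.~Griffiths, \emph{The intermediate Jacobian of the cubic threefold}, Ann. of Math. \textbf{95} (1972), 281--356.

\bibitem[Del71]{deligne:hodge}
P.~Deligne, \emph{Th\'eorie de Hodge, II}, Publ. Math. IH\'ES \textbf{40} (1971), 5--57.

\bibitem[DR10]{dr}
M.~Dettweiler and S.~Reiter, \emph{Rigid local systems and motives of type $G_2$}, with an appendix by M.~Dettweiler and N.~Katz, Compos. Math. \textbf{146} (2010), 929--963.

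\bibitem[GK09]{gk}
G.~van der Geer and A.~Kouvidakis, \emph{A note on Fano surfaces of nodal cubic threefolds}, arXiv:0902.3877.

\bibitem[KLM26]{klm}
T.~Kr\"amer, D.~Litt, and M.~Maculan, \emph{$E_6$-local systems from cubic threefolds}, arXiv:2604.20970.

\bibitem[Kr\"a16]{kramer}
T.~Kr\"amer, \emph{Cubic threefolds, Fano surfaces and the monodromy of the Gauss map}, Manuscripta Math. \textbf{149} (2016), 303--314.

\bibitem[LLS25]{lls}
A.~Landesman, D.~Litt, and W.~Sawin, \emph{Big monodromy for higher Prym representations}, Geom. Topol. \textbf{29} (2025).

\bibitem[Pat16]{patrikis}
S.~Patrikis, \emph{Deformations of Galois representations and exceptional monodromy}, Invent. Math. \textbf{205} (2016), 269--336.

\bibitem[Sch08]{schrijver}
A.~Schrijver, \emph{Tensor subalgebras and first fundamental theorems in invariant theory}, J. Algebra \textbf{319} (2008), 1305--1319.

\bibitem[Ser89]{serre:mw}
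J.-P.~Serre, \emph{Lectures on the Mordell--Weil theorem}, Aspects of Mathematics E15, Vieweg, 1989.

\bibitem[Ser94]{serre:motivic}
J.-P.~Serre, \emph{Propri\'et\'es conjecturales des groupes de Galois motiviques et des repr\'esentations $\ell$-adiques}, Motives (Seattle, 1991), Proc. Sympos. Pure Math. \textbf{55}, Part 1, Amer. Math. Soc., 1994, 377--400.

\bibitem[SGA4]{sga4}
M.~Artin, A.~Grothendieck, and J.-L.~Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas}, Tome 3, Lecture Notes in Math. \textbf{305}, Springer, 1973.

\bibitem[Voi03]{voisin}
C.~Voisin, \emph{Hodge theory and complex algebraic geometry, II}, Cambridge University Press, 2003.

\bibitem[Yun14]{yun}
Z.~Yun, \emph{Motives with exceptional Galois groups and the inverse Galois problem}, Invent. Math. \textbf{196} (2014), 267--337.

\end{thebibliography}

\end{document}
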